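\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Sc}{{\rm R}}
\newcommand{\II}{{\rm II}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
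\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Ricci flow of almost non-negatively curved three-manifolds:\\ optimal dependence on the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every complete three-manifold with $\Ric\ge0$ admits a complete Ricci flow with $\Ric\ge0$, for a time no less than a universal multiple of $\sup_{x,r}\vol B(x,r)/r$. Neither an upper curvature bound nor a non-collapsing condition is assumed. This proves a conjecture of Topping. For closed three-manifolds of almost non-negative Ricci curvature, volume at least $v_0$ and diameter at most $d_0$, it gives the optimal existence time $c\,v_0/d_0$. We also determine how much negative Ricci curvature is allowed in Simon's classification of these manifolds: for $d_0=1$ and $v_0\to0$ the threshold is $(\frac{8}{729}+o(1))v_0^2$.
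\end{abstract}

\section{Introduction and statement of results}

Hamilton used the Ricci flow $\partial_tg=-2\Ric(g)$ to prove the following classification.

\begin{thma}[\cite{Ha82}, \cite{Ha86}]
A closed three-manifold with $\Ric\ge0$ is diffeomorphic to a quotient of $S^3$, $S^2\times\R$ or $\R^3$ by a group of isometries acting freely and properly discontinuously.
\end{thma}

We call the manifolds in this list \emph{standard}. Simon showed that a little negative curvature can be allowed, if volume and diameter are controlled.

\begin{defi}
$\cC(v_0,d_0,\ep)$ is the class of closed Riemannian three-manifolds with $\vol\ge v_0$, $\diam\le d_0$ and $\Ric\ge-\ep$.
\end{defi}

\begin{thmb}[Theorems 1.7, 6.1 and 6.2 of \cite{Si06}]
For all $v_0,d_0>0$ there are $\ep,S,K>0$, depending on $v_0$ and $d_0$, such that every member of $\cC(v_0,d_0,\ep)$ is standard, and its Ricci flow exists on $[0,S)$ with $|\Riem|\le K/t$. For initial data in $\cC(v_0,d_0,\ep_i)$ with $\ep_i\to0$, a subsequence of the flows converges smoothly on $(0,S)$ to a closed solution with $\Ric\ge0$. As $t\to0$ this solution tends to the Gromov--Hausdorff limit of the initial data.
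\end{thmb}

The existence statement was extended to complete manifolds with $\Ric\ge-1$, all of whose unit balls have volume at least $v_0$, by Simon \cite{Si12}, Hochard \cite{Ho} and Simon--Topping \cite{ST}. In all these papers the constants come from compactness arguments with $v_0$ fixed, and no rate is obtained as $v_0\to0$. Under a \emph{sectional} curvature bound more is known. Put
\[
W(g)=\sup\Big\{\frac{\vol B(x,r)}{r}: x\in M,\ r>0\Big\}\in(0,\infty].
\]

\begin{thmc}[Theorem 1 and Corollary 5 of \cite{CW}, in dimension three]
A complete three-manifold $(M,g_0)$ with $\sec\ge0$ has a complete Ricci flow with $\sec\ge0$ on $[0,cW(g_0))$, where $c>0$ is universal.
\end{thmc}

Cabezas-Rivas and Wilking prove this by bounding the loss of volume with Petrunin's estimate $\int_{B(x,r)}\Sc\le Cr$ \cite{Pt}. That estimate fails for three-manifolds with $\Ric\ge0$, as Hao--Zhu \cite{HZ} and Xu \cite{Xu} have recently shown.

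Topping conjectured that every complete three-manifold with $\Ric\ge0$ nevertheless has a complete Ricci flow for a short time; see \cite[Conjecture 7.1]{To} and \cite[Conjecture 1.1]{CM}. The main step so far is due to Lai. It is phrased in terms of Ricci flow spacetimes. These are four-manifolds with a time function and a time vector field, which locally look like ordinary solutions.

\begin{thmd}[Theorem 1.3, the remark following it, and Section 8 of \cite{Lai}]
Let $(M^3,g_0)$ be complete and orientable with $\Ric\ge0$. For some $T>0$ there is a Ricci flow spacetime over $[0,T]$ with initial slice $(M,g_0)$, in which every point of $M$ survives until time $T$, and whose time slices are complete with $\Ric\ge0$.
\end{thmd}

A later slice might contain points which have come in from infinity. So the flow induced on $M$ itself is not known from Theorem D to be complete. Chau and Martens \cite{CM} proved completeness when the volume ratios of large balls decay slowly enough, and for compactly supported perturbations of metrics with $\sec\ge0$. Lee and Topping \cite{LT} constructed a complete flow when the Ricci curvature is pinched.

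Our first theorem settles the conjecture, with the existence time of Theorem C.

\begin{theo}\label{main}
There are universal constants $c,C>0$ with the following property. Let $(M^3,g_0)$ be complete with $\Ric\ge0$. Then there is a smooth Ricci flow $(M,g(t))_{t\in[0,T)}$ with $g(0)=g_0$ and
\[
T\ge c\,W(g_0),
\]
such that every $g(t)$ is complete with $\Ric\ge0$. In particular $T=\infty$ if the volume growth is faster than linear. If all unit balls of $g_0$ have volume at least $v$, then moreover
\begin{equation}\label{distort}
d_{g_0}-C\sqrt{t/v}\le d_{g(t)}\le d_{g_0}\qquad\text{for }0\le t<cv.
\end{equation}
\end{theo}

As a consequence we find the optimal existence time in Theorem B.

\begin{theo}\label{closed}
There is a universal $c>0$ such that, for all $v_0,d_0>0$, there are $\ep,K>0$ depending on $v_0,d_0$ with the following property. The Ricci flow of every member of $\cC(v_0,d_0,\ep)$ exists on $[0,S]$, where
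\[
S=c\,v_0/d_0,
\]
and satisfies $|\Riem|\le K/t$ there.
\end{theo}

\begin{exam}
Let $v_0\le d_0^3/2$. The product of a round sphere of area $v_0/d_0$ and a circle of length $d_0$ lies in $\cC(v_0,d_0,0)$, and becomes singular at time $v_0/(8\pi d_0)$. So the times in Theorems \ref{main} and \ref{closed} are optimal up to the value of $c$.
\end{exam}

We turn to the classification in Theorem B. Let $\ep_*(v)$ be the infimum of those $\ep\ge0$ for which $\cC(v,1,\ep)$ contains a manifold that is not standard. This function is non-decreasing, and Theorem B says that it is positive. Kapovitch and Wilking \cite{KW} showed that for small $\ep$ the fundamental group is virtually nilpotent, whatever the volume. The following collapsing example shows that the volume cannot be ignored in Theorem B.

\begin{exam}\label{nil}
Take the hexagonal flat torus of diameter $1-\ell$, which has area $A=\frac{3\sqrt3}{2}(1-\ell)^2$. Give the circle bundle of Euler number one over it the locally homogeneous connection metric with fibres of length $\ell$. The diameter is at most $1$, the volume is $v=A\ell$, and the Ricci eigenvalues are $\pm\ell^2/(2A^2)=\pm v^2/(2A^4)$. The fundamental group is not virtually abelian, so the manifold is not standard. Hence $\ep_*(v)\le(\frac8{729}+o(1))v^2$ as $v\to0$.
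\end{exam}

This example is asymptotically the worst one.

\begin{theo}\label{threshold}
$\displaystyle\lim_{v\to0}\frac{\ep_*(v)}{v^2}=\frac{8}{729}$.
\end{theo}

By scaling and monotonicity, Theorem \ref{threshold} gives a universal $c>0$ such that, whenever $v_0\le d_0^3$, every member of $\cC(v_0,d_0,c\,v_0^2/d_0^8)$ is standard.

\begin{rema}
The constant $c$ in Theorems \ref{main} and \ref{closed} is not explicit, and neither are $\ep$ and $K$ in Theorem \ref{closed}. We do not know whether the existence time stays linear in the volume under the fixed bound $\Ric\ge-1$. Uniqueness of the non-compact flows is not addressed.
\end{rema}

We now describe the proof of Theorem \ref{main}. Instead of integrating curvature over balls, we integrate it over surfaces which minimise a weighted isoperimetric functional. By stability and Gauss--Bonnet, such a surface loses area at a rate of essentially at most $8\pi$ per component, and the number of components is bounded. Hence a unit ball of volume $w$ which is close to a ball in $\R^2$ or $\R^3$ keeps the isoperimetric inequality of that space while $t\ll w$. The flow then cannot destroy part of the ball, because small half-balls at the edge of what remained would violate the inequality.

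Several ideas here are borrowed. Isoperimetric quantities were followed along the Ricci flow by Hamilton \cite[Section 23]{Ha95} and by Andrews--Bryan \cite{AB}, and an almost Euclidean isoperimetric inequality is the hypothesis of Perelman's pseudolocality theorem \cite{Pe}. Our surfaces are a variant of Gromov's $\mu$-bubbles \cite{Gr}, and we use the Gauss equation as Schoen and Yau do \cite{SY}. Comparing time slices through the concentration of heat flow follows Bamler \cite{Ba}. The choice of scale in Section \ref{secdist} is in the spirit of the rescaling theorem of \cite{KW}. Completeness is deduced from distance estimates at large scales, as in \cite{CM}.

Section \ref{secslices} introduces the flows for which we prove a priori estimates. Section \ref{secarea} contains lower bounds for the area of surfaces. The key estimate, for almost Euclidean balls, is proved in Section \ref{seckey}, and Section \ref{secdist} transfers it to arbitrary balls. Theorems \ref{main} and \ref{closed} are proved in Section \ref{secexist}. Section \ref{secnil}, which may be read on its own, contains the proof of Theorem \ref{threshold}. Appendix A lists the results on Ricci curvature bounds that we quote, Appendix B treats the heat equation, and Appendix C fixes notation.

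\section{Flows with complete slices}\label{secslices}

\begin{defi}
A \emph{flow with complete slices} on $[0,T]$ is a smooth solution $g$ of the Ricci flow on an open subset $\cM\subset N\times[0,T]$, where $N$ is a three-manifold, such that
\begin{itemize}
\item the slices $M_t=\{x:(x,t)\in\cM\}$ are non-empty and connected, and $M_s\subset M_t$ for $s\le t$;
\item each $(M_t,g(t))$ is complete with $\Ric\ge0$.
\end{itemize}
\end{defi}

We write $d_t$, $B_t$, $\vol_t$ for distance, balls and volume in $(M_t,g(t))$. Since $\Ric\ge0$, we have $d_t\le d_s$ on $M_s$ for $s\le t$. For $p\in M_0$ and $r>0$,
\begin{equation}\label{proper}
\{(x,t)\in\cM: d_t(p,x)\le r\}\quad\text{is compact.}
\end{equation}
Indeed, for $t$ near a given $t_0$ the compact ball $\bar B_{t_0}(p,2r+1)$ lies in $M_t$, and $g(t)$ is close to $g(t_0)$ on it. So it contains $\bar B_t(p,r)$.

\begin{lemm}\label{start}
Every complete three-manifold $(M,g_0)$ with $\Ric\ge0$ is the initial slice of a flow with complete slices on some $[0,T]$, $T>0$.
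\end{lemm}

\begin{proof}
For closed $M$ this is in \cite{Ha82}. If $M$ is non-compact, then by Liu \cite{Liu} either $M$ is diffeomorphic to $\R^3$ or its universal cover splits off a line. In the second case $\sec\ge0$ and Theorem C applies.

In the first case take the spacetime of Theorem D, fix $p\in M$, and keep in each slice the component containing $p$. The proof of \eqref{proper} applies to this spacetime. Join any point of a slice to $p$ by a curve. As the curve is moved forward by the time vector field its length does not increase, so it stays in a compact set and survives until time $T$. Thus the time vector field identifies the slices with an increasing family of open subsets of the last one.
\end{proof}

We compare different slices by means of the heat equation. Let $\cL$ be the space of Lipschitz functions on $M_0$ which are constant outside a compact set. The following lemma is proved in Appendix B.

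\begin{lemm}\label{heat}
For each $f\in\cL$ there is a unique bounded continuous function $P_tf$ on $\cM$ which is smooth for $t>0$, solves $(\partial_t-\Delta)P_tf=0$, and has $P_0f=f$. Moreover:
\begin{itemize}
\item[(a)] $P_t$ is linear, preserves order, and $P_t1=1$.
\item[(b)] If $f$ is $1$-Lipschitz, then $P_tf$ is $1$-Lipschitz for $d_t$.
\item[(c)] If $f=(f_1,\dots,f_l)$ has $1$-Lipschitz components and $F:\R^l\to\R$ is smooth, then $|P_t(F(f))-F(P_tf)|\le t\sum_{a,b}\sup|\partial_a\partial_bF|$.
\item[(d)] If $f\ge0$ has compact support, $y\in M_0$ and $\lambda\ge0$, then
\[
\int\cosh(\lambda d_t(y,\cdot))\,P_tf\,d\!\vol_t\le e^{3\lambda^2t}\int\cosh(\lambda d_0(y,\cdot))\,f\,d\!\vol_0 .
\]
\end{itemize}
\end{lemm}

\section{Bounding the area of surfaces from below}\label{secarea}

\begin{lemm}\label{surf}
Let $(M^3,g)$ be complete with $\Ric\ge0$. Let $\Sigma\subset M$ be a non-empty, smooth, properly embedded surface without boundary, with mean curvature $H$.
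\begin{itemize}
\item[(i)] If $z\in\Sigma$ and $|H|\le\Lambda$ on $\Sigma\cap B(z,2r)$, then
\[
\vol B(z,r)\le2r(1+\Lambda r/2)^2\area(\Sigma\cap B(z,2r)).
\]
\item[(ii)] If $H=0$, then $\vol B(y,1)\le4\area(\Sigma)$ for every $y\in M$.
\item[(iii)] If $\Sigma$ has finite area and $H=0$ outside a compact set, then $\Sigma$ is compact.
\end{itemize}
\end{lemm}

\begin{proof}
Every point of $M$ is reached by a shortest geodesic from $\Sigma$. At distance $s$ along such a geodesic, the Jacobian of the normal exponential map is at most $(1+|H|s/2)^2$, with $H$ evaluated at the foot point (Heintze--Karcher \cite{HK}). Points of $B(z,r)$ have $s<r$ and foot points in $B(z,2r)$, which gives (i). On $B(y,1)$ the value of $s$ ranges over an interval of length at most $2$, which gives (ii).

For (iii), fix $y\in M$ and suppose that there are $z_j\in\Sigma$ whose distances $D_j=d(y,z_j)$ satisfy $D_{j+1}\ge4D_j>0$. The balls $B(z_j,D_j/2)$ are disjoint. For large $j$, (i) and Bishop--Gromov give
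\[
\area(\Sigma\cap B(z_j,D_j/2))\ge\frac{2\vol B(z_j,D_j/4)}{D_j}\ge\frac{2}{8^3}\,\frac{\vol B(y,D_j)}{D_j}.
\]
By Fact \ref{linear} the right side is bounded away from zero, so the area is infinite.
\end{proof}

\section{Bounding the loss of volume in an almost Euclidean ball}\label{seckey}

In this section $k\in\{2,3\}$. We consider a sequence of flows with complete slices on $[0,t_i]$, points $y_i$ in their initial slices, and numbers $w_i>0$. Put $\mu_t=w_i^{-1}\vol_t$. We assume that
\begin{equation}\label{setting}
(M^i_0,d_0,\mu_0,y_i)\to(\R^k,|\cdot|,\Leb,0)\qquad\text{and}\qquad t_i/w_i\to0,
\end{equation}
in the pointed measured Gromov--Hausdorff sense. The index $i$ is taken large and is usually omitted. Since $\vol_0B_0(y,1)\le\omega_3$, we have $w\le C$, and so $t_i\to0$. Define
\[
u=P_t\big(4-d_0(y,\cdot)\big)_+,\qquad E(t)=\int(u-3)_+\,d\mu_t,\qquad E_0=\int_{\R^k}(1-|x|)_+\,dx .
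\]
Then $0\le u\le4$, the function $u$ is $1$-Lipschitz, and $E(0)\to E_0$. By Lemma \ref{heat}(d),
\begin{equation}\label{moment}
\int\cosh(d_t(y,\cdot))\,u\,d\mu_t\le C .
\end{equation}
By \eqref{moment} and \eqref{proper}, $E$ is continuous in $t$.

\begin{prop}\label{key}
For large $i$ we have $E(t)>E_0/2$ for all $t\in[0,t_i]$.
\end{prop}

We begin with some rough bounds.

\begin{lemm}\label{rough}
Suppose that $E(t)\ge E_0/2$. Then, for all $\delta\in(0,1]$ and $r>0$,
\[
\{u(\cdot,t)\ge\delta\}\subset B_t(y,D(\delta)),\qquad c(r)\le\mu_t(B_t(y,r))\le C(r),
\]
where the positive constants depend only on the argument shown.
\end{lemm}

\begin{proof}
We have $(u-3)_+\le\min(1,u)$. By \eqref{moment} there is a universal $D\ge1$ such that the complement of $B_t(y,D)$ contributes at most $E_0/4$ to $E(t)$. So $\mu_t(B_t(y,D))\ge E_0/4$, and Bishop--Gromov gives the lower bound $c(r)$.

Let $u(z,t)\ge\delta$ and $d=d_t(y,z)$. Then $u\ge\delta/2$ on $B_t(z,\delta/2)$, and this ball has measure at least $c\delta^3(d+D)^{-3}$. Now \eqref{moment} gives $\delta^4e^d(d+D)^{-3}\le C$, which bounds $d$.

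Finally, $u(z,t)>3$ for some $z$. Then $u\ge2$ on $B_t(z,1)$, so $\mu_t(B_t(z,1))\le C$. Bishop--Gromov gives the upper bound $C(r)$.
\end{proof}

Suppose that Proposition \ref{key} is false. Passing to a subsequence and decreasing $t_i$, we may assume for the rest of this section that
\begin{equation}\label{stop}
E(t)\ge E_0/2\ \text{ on }[0,t_i],\qquad E(t_i)=E_0/2 .
\end{equation}

Fix a smooth $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$, and let $h=\eta(u)$. Then $h(\cdot,t)$ is supported in $B_t(y,D(1))$, and for $t>0$
\begin{equation}\label{hbounds}
|\nabla h|+|(\partial_t-\Delta)h|\le C .
\end{equation}
For a Borel set $\Omega\subset M_t$ let $|\partial\Omega|_t$ be its perimeter, and put
\[
m_t(\Omega)=\int_\Omega h\,d\mu_t,\qquad m_*=E_0/4 .
\]
We call $(\Omega,t)$ \emph{admissible} if $m_t(\Omega)\le m_*$. Note that $m_t(M_t)\ge E(t)\ge2m_*$. If $m_t(\Omega)=m_*$, then both $\Omega$ and its complement meet $B_t(y,D(1))$ in measure at least $m_*$. So Fact \ref{buser} gives a universal $a>0$ such that
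\begin{equation}\label{wall}
m_t(\Omega)=m_*\quad\Longrightarrow\quad w^{-1}|\partial\Omega|_t\ge2a .
\end{equation}
Let $J(m)=\min\{a,\ k\omega_k^{1/k}m^{1-1/k}\}$. For small $m$ this is the isoperimetric profile of $\R^k$.

\begin{lemm}\label{iso}
There are $\delta_i\to0$ such that $w^{-1}|\partial\Omega|_{t_i}\ge J(m_{t_i}(\Omega))-\delta_i$ for all admissible $(\Omega,t_i)$.
\end{lemm}

\begin{proof}
Fix a smooth non-decreasing $\psi:\R\to[0,a]$ with $\psi\le J$ on $[0,\infty)$. Constants denoted by $C_\psi$ depend only on $\psi$. For admissible pairs put
\[
\cF(\Omega,t)=w^{-1}|\partial\Omega|_t-\psi(m_t(\Omega)).
\]
As $J$ is a uniform limit of such functions $\psi$, it is enough to show that $\liminf_i\inf\cF(\cdot,t_i)\ge0$.

\medskip\noindent\emph{Step 1. $\liminf_i\inf\cF(\cdot,0)\ge0$.}
Let $(\Omega_i,0)$ be admissible with $\cF\le0$, so that $w^{-1}|\partial\Omega_i|_0\le a$. By Fact \ref{bv} a subsequence converges to a set $\Omega\subset\R^k$ with $|\partial\Omega|\le\liminf w^{-1}|\partial\Omega_i|_0$. The numbers $m_0(\Omega_i)$ converge to $m=\int_\Omega\eta(4-|x|)\,dx\le m_*$. Since $\int_{\R^k}\eta(4-|x|)\,dx\ge2m_*$, both $\Omega$ and its complement have measure at least $m$. Because $k\ge2$, one of the two has finite measure, and the isoperimetric inequality gives $|\partial\Omega|\ge J(m)\ge\psi(m)$.

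\medskip\noindent\emph{Step 2. A minimiser in space and time.}
Let $L>0$ be a constant, to be chosen below. We minimise
\[
G(\Omega,t)=\cF(\Omega,t)+Lt/w
\]
over all admissible pairs with $t\in[0,t_i]$. Along a minimising sequence the perimeters are bounded, and we may assume that the times converge to some $s$. Each compact subset of $M_s$ lies in all nearby slices, and the metrics converge smoothly on it. So a subsequence of the sets converges in $L^1_{\rm loc}(M_s)$. Perimeter is lower semicontinuous, and $m_t$ passes to the limit because $h$ has compact support in $\cM$. Hence there is a minimiser $(\Omega,s)$.

We claim that $s=0$ if $L$ is large, depending only on $\psi$. Suppose that $s>0$. As $G(\Omega,s)\le G(\emptyset,0)=0$, we have
\begin{equation}\label{areabound}
|\partial\Omega|_s\le aw .
\end{equation}
By \eqref{wall} it follows that $m_s(\Omega)<m_*$, so all small perturbations of $\Omega$ are admissible. Thus $\Omega$ locally minimises perimeter up to an error bounded by a multiple of the change in volume. By the standard regularity theory (see \cite[Part III]{Mag}), followed by Schauder estimates, we may take $\Omega$ to be open with $\Sigma=\partial\Omega$ a smooth properly embedded surface. With respect to the outer normal $\nu$,
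\begin{equation}\label{first}
H=\psi'h,
\end{equation}
where $\psi'$ and $\psi''$ are always evaluated at $m_s(\Omega)$. By Lemma \ref{surf}(iii), $\Sigma$ is compact.

Consider a component of $\Sigma$. If it meets the support of $h$, then Lemma \ref{surf}(i) with $r=1$ and Lemma \ref{rough} show that its area is at least $w/C_\psi$. Otherwise it is minimal, and Lemma \ref{surf}(ii) gives the same bound. By \eqref{areabound} there are at most $C_\psi$ components, and so
\begin{equation}\label{euler}
\chi(\Sigma)\le C_\psi .
\end{equation}

Now move $\Sigma$ with unit normal speed. The second derivative of $w\cF$ is non-negative, that is,
\[
\int_\Sigma\big(H^2-|\II|^2-\Ric(\nu,\nu)\big)-\psi'\int_\Sigma(\partial_\nu h+Hh)-\frac{\psi''}{w}\Big(\int_\Sigma h\Big)^2\ge0 .
\]
By \eqref{first}, \eqref{hbounds} and \eqref{areabound} this implies
\begin{equation}\label{stable}
\int_\Sigma\big(|\II|^2+\Ric(\nu,\nu)\big)\le C_\psi w .
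\end{equation}

\medskip\noindent\emph{Step 3. The time derivative.}
For $t$ slightly less than $s$, the pair $(\Omega\cap M_t,t)$ is admissible and its set has boundary $\Sigma$. We differentiate $G$ along this family at $t=s$. The Gauss equation reads
\[
\Sc-\Ric(\nu,\nu)=2K_\Sigma+|\II|^2+\Ric(\nu,\nu)-H^2 .
\]
With Gauss--Bonnet, \eqref{euler} and \eqref{stable}, it gives
\[
\frac{d}{dt}\area_t(\Sigma)=-\int_\Sigma\big(\Sc-\Ric(\nu,\nu)\big)\ge-4\pi\chi(\Sigma)-C_\psi w\ge-C_\psi .
\]
Since $\Sc\ge0$, we obtain from \eqref{hbounds}, \eqref{areabound} and Lemma \ref{rough} that
\[
\frac{d}{dt}m_t(\Omega)=\int_\Omega(\partial_th-\Sc h)\,d\mu_s\le\frac1w\int_\Sigma\partial_\nu h+\int_\Omega|(\partial_t-\Delta)h|\,d\mu_s\le C .
\]
As $\psi'\ge0$ and $w\le C$, we conclude that $\frac{d}{dt}G\ge(L-C_\psi)/w$, with $C_\psi$ independent of $L$. For $L=C_\psi+1$ this makes $G$ smaller at slightly earlier times, a contradiction. (The computation is also valid if $\Sigma$ is empty.)

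So $s=0$, and therefore $\inf\cF(\cdot,t_i)\ge\inf\cF(\cdot,0)-Lt_i/w$. Step 1 and \eqref{setting} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose uniformly bounded $1$-Lipschitz functions $f_1,\dots,f_k$ of compact support on $M_0^i$ which converge, uniformly on $B_0(y,4)$, to the coordinate functions of $\R^k$. For example, take $d_0(q,\cdot)-d_0(q,y)$ for suitable distant points $q$, and truncate between $\pm(8-d_0(y,\cdot))_+$. Let $Z=(P_tf_1,\dots,P_tf_k)$.

By Lemma \ref{rough}, a subsequence of $(M^i_{t_i},d_{t_i},\mu_{t_i},y_i)$ converges to a space $(Y,d,\mu,y)$ in which $\mu$ has full support. The functions $u$ and $Z$ converge to functions on $Y$ with $1$-Lipschitz components, which we denote by the same letters. The sets $\{u\ge\delta\}\subset Y$ are compact, and \eqref{stop} gives
\begin{equation}\label{half}
\int_Y(u-3)_+\,d\mu=E_0/2 .
\end{equation}

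We first bound $\mu$ from above. Let $F\ge0$ be smooth with compact support in $\R^k\times(0,\infty)$. The support of $F(Z,u)$ has bounded $\mu_{t_i}$-measure. So Lemma \ref{heat}(c), and (d) with $\lambda=0$, show that
\[
\int F(Z,u)\,d\mu_{t_i}\le\int F(Z,u)\,d\mu_0+C_F\,t_i .
\]
In the limit,
\[
\int_YF(Z,u)\,d\mu\le\int_{\R^k}F(x,4-|x|)\,dx .
\]
As $\mu$ has full support, it follows that $u=4-|Z|$ on $\{u>0\}$. It also follows that the push-forward $\sigma$ of $\mu|_{\{u>2\}}$ under $Z$ satisfies $\sigma\le\Leb$. The measure $\sigma$ is carried by $X=Z(\{u>2\})$, which is a non-empty, relatively closed subset of the open ball $B(0,2)\subset\R^k$.

Next we bound $\mu$ from below. Let $u(z)>2$ and $V(r)=\mu(B(z,r))$. Let $Q(x,r)$ be the coordinate cube with centre $x$ and side $2r$. For small $r$ we have $u>2$ on $\bar B(z,r)$, and hence
\begin{equation}\label{cube}
0<V(r)\le\sigma(Q(Z(z),r))\le(2r)^k .
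\end{equation}
So small balls about points $z_i\to z$ are admissible, and $h=1$ on them. Apply Lemma \ref{iso} to these balls, integrate in the radius by the coarea formula, and let $i\to\infty$. For small $r_1<r_2$ this gives
\[
V(r_2)-V(r_1)\ge\int_{r_1}^{r_2}k\omega_k^{1/k}V(r)^{1-1/k}\,dr .
\]
Thus the non-decreasing function $V^{1/k}$ has derivative at least $\omega_k^{1/k}$ almost everywhere, and $V(r)\ge\omega_kr^k$. Now $\omega_2/4=\pi/4$ and $\omega_3/8=\pi/6$. By \eqref{cube}, for every $x\in X$ and all small $r$,
\begin{equation}\label{density}
\sigma(Q(x,r))\ge\frac\pi6\,\Leb(Q(x,r)).
\end{equation}

If $X\ne B(0,2)$, there is an open ball which is disjoint from $X$ and has a point $x\in X$ on its boundary. Then $\limsup_{r\to0}\Leb(X\cap Q(x,r))/\Leb(Q(x,r))\le\frac12$, because the cube is centrally symmetric. This contradicts \eqref{density}, since $\pi/6>1/2$. So $X=B(0,2)$, and \eqref{density} with Lebesgue's differentiation theorem gives $\sigma\ge\frac\pi6\Leb$ on this ball. But then
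\[
\int_Y(u-3)_+\,d\mu=\int(1-|x|)_+\,d\sigma\ge\frac\pi6E_0>\frac{E_0}2,
\]
which contradicts \eqref{half}.
\end{proof}

\section{Bounding distances and volumes in terms of the initial volume}\label{secdist}

Proposition \ref{key} says nothing about balls which look one-dimensional. For these we pass to the scale of the cross-section. The next lemma does so while keeping the ratio of volume to radius.

\begin{lemm}\label{cross}
Let $(M^3,g)$ be complete with $\Ric\ge0$. Let $\gamma:[-L,L]\to M$, $L\ge10$, be a minimising unit speed geodesic, and let $y=\gamma(0)$. Then there are $\rho\in(0,1]$ and $z\in B(y,7\rho)$ such that
\[
\vol B(y,\rho)\ge c\rho\vol B(y,1)\qquad\text{and}\qquad d(z,\gamma)\ge\rho/2 .
\]
\end{lemm}

\begin{proof}
Let $q=\gamma(-10)$ and $A_r=\{z\in B(y,7):|d(q,z)-10|<r\}$. Near $y$ the level set $\{d(q,\cdot)=10\}$ is a smooth surface, so $A_{r/2}\not\subset\bar B(y,2r)$ for small $r$. Let $\rho$ be the largest of the numbers $r=1,\frac12,\frac14,\dots$ with this property. Then $A_\rho\subset B(y,7\rho)$: by definition if $\rho=1$, and by maximality otherwise.

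Choose $z\in A_{\rho/2}$ with $d(y,z)>2\rho$. If $d(z,\gamma(s))<\rho/2$, then $|s|<8$, so $d(q,\gamma(s))=10+s$ and hence $|s|<\rho$. This gives $d(y,z)<2\rho$, which is false. So $d(z,\gamma)\ge\rho/2$.

Consider the minimising geodesics from $q$ to points of $B'=B(\gamma(2),1)$. Their lengths lie in $(11,13)$, and their points at parameter $s\in(10-\rho,10+\rho)$ lie in $A_\rho$. In polar coordinates at $q$, the volume density divided by $s^2$ is non-increasing. Hence $\vol A_\rho\ge\rho(9/13)^2\vol B'$. Bishop--Gromov gives $\vol B'\ge3^{-3}\vol B(y,1)$ and $\vol B(y,\rho)\ge7^{-3}\vol A_\rho$.
\end{proof}

\begin{lemm}\label{select}
Let $(M_i^3,g_i)$ be complete with $\Ric\ge0$ and diameter at least $1$. Let $x_i\in M_i$ and $t_i>0$ satisfy $t_i/\vol B(x_i,1)\to0$. After passing to a subsequence, there are $k\in\{2,3\}$, $y_i\in B(x_i,1)$, $\rho_i\in(0,1]$ and $w_i>0$ such that $t_i/(\rho_i^2w_i)\to0$ and
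\[
(M_i,\ \rho_i^{-1}d_{g_i},\ w_i^{-1}\rho_i^{-3}\vol_{g_i},\ y_i)\to(\R^k,|\cdot|,\Leb,0).
\]
\end{lemm}

\begin{proof}
Call a (sub)sequence $(y_i,\rho_i)$ \emph{good} if
\[
\rho_i\to0,\qquad\limsup d(x_i,y_i)\le\tfrac12,\qquad t_i\rho_i/\vol B(y_i,\rho_i)\to0 .
\]
By a limit of such a sequence we mean a limit of $(M_i,\rho_i^{-1}d_{g_i},y_i)$ with normalised volume measures. By Bishop--Gromov, a good sequence stays good if we move $y_i$ by a bounded multiple of $\rho_i$, or multiply $\rho_i$ by a fixed factor. So by a diagonal argument, every tangent cone of a limit of a good sequence is again such a limit.

Let $y_i$ be the midpoint of a minimising geodesic of length $\frac12$ starting at $x_i$. If $s_i\to0$ slowly enough, then $(y_i,s_i)$ is good. Lemma \ref{cross}, applied to $s_i^{-2}g_i$, gives $\rho_i\le s_i$ such that $(y_i,\rho_i)$ is good and its limit contains a line and a point off that line. By Fact \ref{split} the limit is $\R\times Y$, where $Y$ is not a point.

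A tangent cone of $Y$ at an interior point of a geodesic contains a line. So some good sequence has a limit $\R^2\times Y'$. If $Y'$ is not a point, we repeat the argument and obtain $\R^3$. In both cases the limit measure is a multiple of Lebesgue measure, by Fact \ref{split}. For the final good sequence put $w_i=\vol B(y_i,\rho_i)/(\omega_k\rho_i^3)$.
\end{proof}

We can now prove our main a priori estimate.

\begin{theo}\label{apriori}
There are universal constants $c_1>0$ and $C_1\ge2$ with the following property. Consider a flow with complete slices on $[0,T]$. Let $x\in M_0$, $r>0$ and $t\in[0,T]$ satisfy
\begin{equation}\label{time}
t\le c_1\frac{\vol_0B_0(x,r)}{r}.
\end{equation}
Then
\begin{itemize}
\item[(i)] $|P_tf(x)-f(x)|\le C_1r$ for every $1$-Lipschitz $f\in\cL$;
\item[(ii)] $\vol_tB_t(x,C_1r)\ge t^{3/2}$.
\end{itemize}
\end{theo}

\begin{proof}
If $r>\diam M_0$ we may replace $r$ by the diameter. So after scaling, $r=1\le\diam M_0$. Let $D=D(1)$ be as in Lemma \ref{rough}, and put $C_1=D+7$. If no $c_1$ works, there is a sequence of counterexamples with $t_i/\vol_0B_0(x_i,1)\to0$. In particular $t_i\to0$.

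Choose $y_i,\rho_i,w_i$ by Lemma \ref{select}. The flows rescaled by $\rho_i^{-2}$ satisfy \eqref{setting}. We apply Proposition \ref{key} and Lemma \ref{rough}, scale back, and drop the index. With $b=(1-d_0(y,\cdot)/(4\rho))_+$, we find a point $z\in B_t(y,D\rho)$ such that
\[
P_tb(z)>3/4,\qquad\text{and we have}\qquad\vol_tB_t(y,\rho)\ge c\,w\rho^3 .
\]
Since $t/\rho^2=o(w)$ and $w\le C$, we have $t^{3/2}=o(w\rho^3)$. As $d_t(x,y)\le d_0(x,y)<1$, (ii) holds for large $i$.

Let $f\in\cL$ be $1$-Lipschitz. Subtracting a constant, we may assume that $P_tf(z)=0$. Then $P_t(f^2)(z)\le2t$ by Lemma \ref{heat}(c). On $M_0$ we have $f^2\ge(|f(y)|-4\rho)_+^2\,b$. Applying $P_t$ gives $\frac34(|f(y)|-4\rho)_+^2\le2t$, so $|f(y)|\le5$ for large $i$. Hence $|f(x)|\le6$, while $|P_tf(x)|\le d_t(x,z)\le D+1$. So (i) holds too, a contradiction.
\end{proof}

\begin{coro}\label{dist}
If \eqref{time} holds for both $(x,r)$ and $(x',r')$, then
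\[
d_t(x,x')\ge d_0(x,x')-C_1(r+r').
\]
\end{coro}

\begin{proof}
Let $f=(d_0(x,x')-d_0(x,\cdot))_+$. Then $f(x)-f(x')=d_0(x,x')$, and $P_tf(x)-P_tf(x')\le d_t(x,x')$. Apply Theorem \ref{apriori}(i) at both points.
\end{proof}

\section{Three-manifolds of non-negative and almost non-negative Ricci curvature}\label{secexist}

A non-compact manifold with $\Ric\ge0$ has at least linear volume growth. This is exactly what is needed to use Corollary \ref{dist} at all large scales for one and the same time.

\begin{lemm}\label{complete}
There is a universal $c_2\in(0,c_1]$ with the following property. Consider a flow with complete slices, with $M_0$ non-compact, and let $t\le c_2\vol_0B_0(x,r)/r$. Then
\begin{equation}\label{linearbound}
d_t(x,x')\ge\tfrac12d_0(x,x')-C_1r\qquad\text{for all }x'\in M_0,
\end{equation}
and $M_t=M_0$.
\end{lemm}

\begin{proof}
Let $D=d_0(x,x')$. We may assume that $D\ge r$. Put $r'=D/(2C_1)$. By Bishop--Gromov and Fact \ref{linear},
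\[
\frac{\vol_0B_0(x',r')}{r'}\ge\frac{2C_1}{(4C_1)^3}\,\frac{\vol_0B_0(x,D)}{D}\ge c\,\frac{\vol_0B_0(x,r)}{r}.
\]
So for small $c_2$ Corollary \ref{dist} applies, and gives \eqref{linearbound}.

By \eqref{linearbound}, a sequence in $M_0$ which converges in $M_t$ is bounded for the complete metric $g(0)$. Its limit therefore lies in $M_0$. So $M_0$ is both open and closed in the connected manifold $M_t$.
\end{proof}

To exclude singularities we use the following local form of Simon's curvature estimate.

\begin{fact}[Lemma 4.1 of \cite{ST}]\label{local}
For each $v>0$ there are $\hat T,\hat C>0$ with the following property. If $(N^3,g(t))_{t\in[0,T]}$ is a complete Ricci flow with $\Ric\ge-1$ and $\vol_0B_0(x,1)\ge v$, then $|\Riem|(x,t)\le\hat C/t$ for $0<t\le\min(T,\hat T)$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{start} and \ref{complete}, every complete metric with $\Ric\ge0$ on $M$ has a complete Ricci flow with $\Ric\ge0$ for a short time. (For closed $M$, the equality $M_t=M_0$ is automatic.) By Zorn's lemma there is such a flow $(M,g(t))_{t\in[0,T)}$ starting from $g_0$ which cannot be extended to a longer one.

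Suppose that $T<c_2\vol_0B_0(x,r)/r$ for some $x$ and $r$. By Theorem \ref{apriori}(ii),
\[
\vol_tB_t(x,C_1r)\ge(T/2)^{3/2}\qquad\text{for }t\in[T/2,T).
\]
Let $U\subset M$ be compact. Since $d_t\le d_0$, Bishop--Gromov gives $v>0$ such that $\vol_tB_t(x',1)\ge v$ for all $x'\in U$ and $t\in[T/2,T)$. Put $\tau=\min(\hat T(v),T/4)$. Applying Fact \ref{local} on the intervals $[t-\tau,t]$, we get $|\Riem|\le\hat C/\tau$ on $U\times[3T/4,T)$.

As $U$ was arbitrary, Shi's local derivative estimates \cite{Shi} show that the flow extends smoothly to $M\times[0,T]$, with $\Ric(g(T))\ge0$. If $M$ is non-compact, then \eqref{linearbound} bounds the $g(t)$-length of every curve from $x$ to $x'$ from below. This bound passes to the limit $t\to T$, so $g(T)$ is complete. We may therefore continue the flow from $g(T)$ for a short time. The result is smooth across $t=T$, because the equation expresses all time derivatives by space derivatives. This contradicts the choice of the flow. Hence $T\ge c_2W(g_0)$.

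If all unit balls have volume at least $v$, then $\vol_0B_0(x,r)/r\ge vr^2$ for $r\le1$. Corollary \ref{dist} with $r=r'=\sqrt{t/(c_1v)}$ gives \eqref{distort}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $S=c_2v_0/(4d_0)$. If the theorem fails for this $S$, there are $(M_i,g_i)\in\cC(v_0,d_0,\ep_i)$, $\ep_i\to0$, whose flows either become singular by time $S$ or satisfy $\sup_{t\le S}t|\Riem|\ge i$.

By Theorem B, the flows satisfy $|\Riem|\le K_0/t$ on a fixed interval $(0,S_0)$. A subsequence converges there to a closed solution $(M,g(t))$ with $\Ric\ge0$, which tends to the Gromov--Hausdorff limit of the $(M_i,g_i)$ as $t\to0$. By Fact \ref{volume}, used once for $i\to\infty$ and once for $t\to0$, there is $t_0\in(0,\min(S_0,S))$ with
\[
W(g(t_0))\ge\frac{\vol(M,g(t_0))}{\diam(M,g(t_0))}\ge\frac{v_0}{2d_0}.
\]
By the proof of Theorem \ref{main}, $g$ extends smoothly to $(0,t_0+2S)$. After pulling back by diffeomorphisms, $g_i(t_0)\to g(t_0)$ smoothly. On a closed manifold the flow depends continuously on its initial value. So for large $i$ the flows $g_i(t)$ exist on $[t_0,S]$ with uniformly bounded curvature, a contradiction.
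\end{proof}

\section{Bounding the volume of a non-standard manifold}\label{secnil}

In view of Example \ref{nil}, Theorem \ref{threshold} follows from the next proposition, since $(\frac{27}{4}\sqrt2)^{-2}=\frac{8}{729}$.

\begin{prop}
Let $(M_i,g_i)$ be closed three-manifolds which are not standard, with $\diam\le1$ and $\Ric\ge-\ep_i$, where $\ep_i\to0$. Then
\[
\vol(M_i,g_i)\le\Big(\frac{27}{4}+o(1)\Big)\sqrt{2\ep_i}.
\]
\end{prop}

\begin{proof}
We drop the index, and all limits refer to $i\to\infty$.

\medskip\noindent\emph{Step 1. Topology.}
By \cite[Theorem 1]{KW}, $\pi_1(M)$ is virtually nilpotent. By geometrisation, $M$ is then modelled on $S^3$, $S^2\times\R$, $\R^3$ or Nil (see \cite[Section 1.11]{AFW}, and \cite{MS}, \cite{DL} for the passage from a finite cover to $M$). As $M$ is not standard, it is modelled on Nil.

So $M$ is orientable, and is Seifert fibred with non-zero Euler number over a Euclidean orbifold without reflector curves \cite[Section 4]{Sc}. The translation subgroup of the orbifold group determines a regular cover $\hat M\to M$, whose deck group $G$ has order $n\le12$. The manifold $\hat M$ is a circle bundle over the torus with Euler number $e\ne0$, and $G$ acts faithfully on $H^1(\hat M;\R)=\R^2$.

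Let $p$ be the order of the subgroup of $G$ which preserves the orientation of this plane. If $n\ne p$, then $n=2p$. In that case the quotient of $\hat M$ by a remaining element is an orientable circle bundle over the Klein bottle, with Euler number $\pm e/2$, so $e$ is even. In both cases
\begin{equation}\label{np}
n/|e|\le p .
\end{equation}
We work on $\hat M$, which has diameter at most $24$. Means and $L^q$ norms refer to the volume measure normalised to mass one. By Fact \ref{buser},
\begin{equation}\label{poincare}
\|\nabla F\|_1\to0\quad\Longrightarrow\quad\|F-\operatorname{mean}F\|_1\to0 .
\end{equation}

\medskip\noindent\emph{Step 2. A lower bound for the Hopf invariant.}
Let $\alpha,\beta$ be an $L^2$-orthonormal basis of the harmonic one-forms. Bochner's formula gives $\|\nabla\alpha\|_2,\|\nabla\beta\|_2\le\sqrt\ep$. By Fact \ref{sup}, every harmonic one-form of unit $L^2$ norm has length at most $1+o(1)$ everywhere. Put $\omega=\alpha\wedge\beta$ and $\theta=*\omega$, so that $\|\nabla\theta\|_2\to0$. By \eqref{poincare}, the Gram matrix of $(\alpha,\beta,\theta)$ tends to the identity in $L^1$.

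Since $e\ne0$, the form $\omega$ is exact. Let $\gamma$ be its coexact primitive, and write $\gamma=\lambda\xi$ with $\lambda>0$ and $\|\xi\|_2=1$. As $\alpha$ and $\beta$ are divergence free, $*d\theta=\nabla_\beta\alpha-\nabla_\alpha\beta$. From $\int\theta\wedge d\gamma=\int d\theta\wedge\gamma$ we obtain
\begin{equation}\label{lambda}
1+o(1)=\|\theta\|_2^2=\lambda\operatorname{mean}\big(\nabla\alpha(\beta,\xi)-\nabla\beta(\alpha,\xi)\big).
\end{equation}
In particular $\lambda\to\infty$. Bochner's formula for $\xi$ now gives $\|\nabla\xi\|_2^2\le\lambda^{-2}\|\omega\|_2^2+\ep\to0$.

Coexact forms are $L^2$-orthogonal to harmonic ones. So by \eqref{poincare} we have, in $L^1$,
\[
|\xi|^2\to1,\qquad\langle\xi,\alpha\rangle\to0,\qquad\langle\xi,\beta\rangle\to0,\qquad\langle\xi,\theta\rangle-\kappa\to0,
\]
where $\kappa$ is the mean of $\langle\xi,\theta\rangle$. As the frame $(\alpha,\beta,\theta)$ becomes orthonormal in measure, $\kappa^2\to1$. Also $\langle\xi,\alpha\rangle^2$ and $\langle\xi,\beta\rangle^2$ tend to $0$ in $L^1$, since they do so in measure and are dominated by $2|\xi|^2$.

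The tensor $\nabla\alpha$ is symmetric, so
\[
|\nabla\alpha(\beta,\xi)|^2\le\tfrac12|\nabla\alpha|^2\big(|\beta|^2|\xi|^2+\langle\beta,\xi\rangle^2\big),
\]
and likewise with $\alpha$ and $\beta$ exchanged. By Cauchy--Schwarz, \eqref{lambda} yields $\lambda\sqrt{2\ep}\ge1-o(1)$. Therefore
\begin{equation}\label{hopflower}
\Big|\int_{\hat M}\gamma\wedge\omega\Big|=\lambda|\kappa|\vol\hat M\ge(1-o(1))\frac{n\vol M}{\sqrt{2\ep}} .
\end{equation}

\medskip\noindent\emph{Step 3. The value of the Hopf invariant.}
Integrating $(\alpha,\beta)$ gives the Albanese map $\Phi:\hat M\to\mathbb T$ to a flat torus, of area $A$ say. It has Lipschitz constant at most $1+o(1)$, and it pulls back the area form $\omega_{\mathbb T}$ to $\omega$.

As in Whitehead's formula \cite{Wh}, the number $\int\gamma\wedge\omega$ depends only on the homotopy class of $\Phi$. Indeed, it does not depend on the choice of primitive, because $\omega$ is exact. For a homotopy $\Psi$ we have $\Psi^*\omega_{\mathbb T}=d\tilde\gamma$ for some $\tilde\gamma$, and $d(\tilde\gamma\wedge d\tilde\gamma)=\Psi^*(\omega_{\mathbb T}\wedge\omega_{\mathbb T})=0$, so Stokes' theorem applies.

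Both $\Phi$ and the bundle projection induce isomorphisms on $H^1(\,\cdot\,;\Z)$. So they are homotopic, after a linear identification of the two tori. For the projection, we may take $\gamma$ to be $\pm A/e$ times a suitable connection form with fibre integral one. Hence
\begin{equation}\label{hopf}
\Big|\int_{\hat M}\gamma\wedge\omega\Big|=\frac{A^2}{|e|}.
\end{equation}
In particular $\Phi$ is onto. Otherwise $\gamma$ could be pulled back from $\mathbb T$ minus a point, and $\gamma\wedge\omega$ would vanish.

\medskip\noindent\emph{Step 4. The area of the base.}
The group $G$ acts faithfully and isometrically on $\mathbb T$, and $\Phi$ is equivariant. So $\mathbb T/G$ has area $A'=A/n$ and diameter $\delta\le1+o(1)$. By \eqref{hopflower}, \eqref{hopf} and \eqref{np},
\[
\vol M\le(1+o(1))\sqrt{2\ep}\ p\,A'^2 .
\]
It remains to show that $pA'^2\le\frac{27}{4}\delta^4$.

A non-trivial rotation of $\mathbb T$ has a fixed point. So if $G$ does not act freely, some point has a stabiliser of order $q\ge\max(p,2)$. The ball of radius $\delta$ about its image covers $\mathbb T/G$, so $A'\le\pi\delta^2/q$. This gives $pA'^2\le\frac{\pi^2}{2}\delta^4<\frac{27}{4}\delta^4$.

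If $G$ acts freely, then $p=1$ and $\mathbb T/G$ is a flat torus or Klein bottle. By Euler's formula, the cut locus of a point is a graph with at most three edges. The Dirichlet domain is thus a convex polygon with at most six sides, contained in a disc of radius $\delta$. Hence $A'\le\frac{3\sqrt3}{2}\delta^2$, as required.
\end{proof}

\appendix

\section{Results on lower Ricci curvature bounds}

All manifolds in this appendix are complete and three-dimensional.

\begin{fact}[Calabi, Yau]\label{linear}
If $M$ is non-compact with $\Ric\ge0$ and $0<r\le D$, then
\[
\frac{\vol B(x,D)}{D}\ge\frac1{18}\,\frac{\vol B(x,r)}{r}.
\]
\end{fact}

\begin{proof}
This is clear for $D\le6r$. Otherwise choose $q$ at distance $s=D/3$ from $x$. Then $B(x,r)\subset B(q,s+r)\setminus B(q,s-r)$. By Bishop--Gromov this annulus has volume at most $\frac{6r}{s}\vol B(q,s+r)\le\frac{18r}{D}\vol B(x,D)$.
\end{proof}

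\begin{fact}[\cite{Bu}]\label{buser}
If $\Ric\ge-r^{-2}$ and $B$ is a ball of radius $r$, then $\int_B|F-F_B|\le Cr\int_B|\nabla F|$, where $F_B$ is the mean of $F$ over $B$. In particular $\min\{\vol(B\cap\Omega),\vol(B\setminus\Omega)\}\le Cr|\partial\Omega|$ for all Borel sets $\Omega$.
\end{fact}

\begin{fact}[\cite{CC96}, \cite{CC97}, \cite{Gi}]\label{split}
A sequence of pointed manifolds with $\Ric\ge0$ and normalised volume measures has a subsequence converging in the pointed measured Gromov--Hausdorff sense. The limit is an ${\rm RCD}(0,3)$ space. An ${\rm RCD}(0,N)$ space which contains a line is isomorphic, as a metric measure space, to $(\R,\Leb)\times Y$. Here $Y$ is ${\rm RCD}(0,N-1)$ if $N\ge2$, and a point if $N<2$.
\end{fact}

\begin{fact}[Corollary 3.4 and Proposition 3.6 of \cite{ABS}; see also Proposition 1.28 of \cite{BPS}]\label{bv}
Along a convergent sequence as in Fact \ref{split}, Borel sets whose normalised perimeters are bounded have a subsequence converging in $L^1_{\rm loc}$. The perimeter of the limit is at most the lower limit of these perimeters.
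\end{fact}

\begin{fact}[\cite{CC97}]\label{volume}
If members of $\cC(v_0,d_0,1)$ converge in the Gromov--Hausdorff sense, then their volumes converge to the three-dimensional Hausdorff measure of the limit.
\end{fact}

\begin{fact}[Gallot; see Chapter 9 of \cite{Pet}]\label{sup}
If $M$ is closed with $\diam\le24$ and $\Ric\ge-\ep\ge-1$, then every harmonic one-form satisfies $\sup|\alpha|\le e^{C\sqrt\ep}\|\alpha\|_2$, the norm being taken with the normalised measure.
\end{fact}

\section{The heat equation on a flow with complete slices}

We prove Lemma \ref{heat}. Fix $p\in M_0$. In the next paragraph only, constants may depend on the flow.

\medskip\noindent\emph{The maximum principle.}
By \eqref{proper} the curvature is bounded where $d_t(p,\cdot)\le1$. So by \cite[Lemma 8.3(a)]{Pe}, $(\partial_t-\Delta)d_t(p,\cdot)\ge-C$ elsewhere, in the barrier sense. Let $\zeta$ be smooth and unbounded, with $\zeta=0$ on $[0,2]$, $0\le\zeta'\le1$ and $\zeta''\le1$. Then
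\[
\varphi=\zeta(d_t(p,\cdot))+(C+2)t
\]
is non-negative, proper on $\cM$, $1$-Lipschitz in space, and satisfies $(\partial_t-\Delta)\varphi\ge1$. If $v$ is a bounded subsolution with $v\le0$ at $t=0$, then $v-\delta\varphi$ cannot have a positive maximum for any $\delta>0$. So $v\le0$. This gives uniqueness and, once existence is known, (a).

\medskip\noindent\emph{Existence.}
We may subtract a constant from $f$, and approximate it uniformly by smooth functions with supports in a fixed compact set and almost the same Lipschitz constant. By the maximum principle and interior estimates, it is therefore enough to treat smooth $f$ of compact support.

Given $j$, use \eqref{proper} to divide $[0,T]$ into finitely many intervals $I$, each with a compact smooth domain $U_I$, such that $U_I\times I\subset\cM$ and $B_t(p,j)\subset U_I$ for $t\in I$. Solve the heat equation with zero boundary values on these cylinders one after another. At each new interval, start from the previous solution, extended by zero and restricted to the new domain. The resulting function $u_j$ satisfies $|u_j|\le\sup|f|$ and solves the heat equation where $d_t(p,\cdot)<j$. By interior estimates a subsequence converges to a solution $u=P_tf$, which is smooth up to $t=0$.

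\medskip\noindent\emph{Proof of (b).}
Under Ricci flow, $(\partial_t-\Delta)|\nabla u|^2=-2|\nabla^2u|^2$. Let $\phi=(1-\varphi/L)_+$. Where $\phi>0$ we have $(\partial_t-\Delta)\phi^2\le0$, and so
\[
(\partial_t-\Delta)(\phi^2|\nabla u|^2)\le-2\phi^2|\nabla^2u|^2+8\phi|\nabla\phi||\nabla u||\nabla^2u|\le8L^{-2}|\nabla u|^2 .
\]
Since $(\partial_t-\Delta)u^2=-2|\nabla u|^2$, the function $\phi^2|\nabla u|^2+4L^{-2}u^2$ is a subsolution on $\{\phi>0\}$. Hence $\phi^2|\nabla u|^2\le\sup|\nabla f|^2+4L^{-2}\sup f^2$. Now let $L\to\infty$.

\medskip\noindent\emph{Proof of (c).}
The function $P_t(F(f))-F(P_tf)$ vanishes at $t=0$. Applying $\partial_t-\Delta$ to it gives $\sum_{a,b}\partial_a\partial_bF\,\langle\nabla P_tf_a,\nabla P_tf_b\rangle$. Use (b) and the maximum principle.

\medskip\noindent\emph{Proof of (d).}
Let $\Theta=\cosh(\lambda d_t(y,\cdot))$. Then $\partial_t\Theta\le0$, and Laplacian comparison gives $\Delta\Theta\le3\lambda^2\Theta$ in the sense of distributions. On each cylinder $u_j\ge0$, and $u_j$ vanishes on the boundary. As $\Sc\ge0$,
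\[
\frac{d}{dt}\int_{U_I}\Theta u_j\,d\!\vol_t\le\int_{U_I}\Theta\,\Delta u_j\,d\!\vol_t\le3\lambda^2\int_{U_I}\Theta u_j\,d\!\vol_t .
\]
Passing from one cylinder to the next does not increase the integral. Fatou's lemma now gives (d).

\section{Notation}

Manifolds are connected and have no boundary. $\Sc$, $\Ric$ and $\Riem$ are the scalar, Ricci and full curvatures. For a surface $\Sigma$, $\II$ is the second fundamental form, $H$ its trace, $K_\Sigma$ the Gauss curvature and $\chi(\Sigma)$ the Euler characteristic. $\Leb$ is Lebesgue measure, $\omega_k$ is the volume of the unit ball in $\R^k$, and $s_+=\max(s,0)$. The letters $c$ and $C$ without subscript denote positive universal constants, which may change from line to line.

\end{document}
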